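\documentclass[11pt]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\p}{\partial}
\newcommand{\A}{\mathcal{A}}
\newcommand{\K}{\mathcal{C}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\n}{\mathfrak{n}}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\MS}{MS}
\DeclareMathOperator{\WF}{WF}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title{Analytic Singularities at Points of Finite Type for Operators with Complex Principal Symbols}
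\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study where the solutions of an analytic equation $Pu=0$ with complex principal symbol $p$ can be singular. Suppose that the first non-vanishing Poisson bracket of $\re p$ and $\im p$ at a point $\rho$ has length $k$. We construct a closed convex cone $\K_k$, depending only on $k$, with two properties. If the brackets of length $k$ lie outside $\K_k$, then $P$ is analytic hypoelliptic at $\rho$. If they lie in its interior, then some microlocal solution is singular exactly at $\rho$. The cone is trivial for odd $k$, so that every point of odd type is hypoelliptic, which Tr\'epreau and Himonas had proved under additional hypotheses. At every point of finite type, at least one of $P$ and $P^*$ is hypoelliptic. The results hold for semiclassical, classical and global analytic singularities. They extend the regularizing part of White's theorem on Schr\"odinger equations to quadratic Hamiltonians whose real part changes sign.
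\end{abstract}

\tableofcontents

\section{Introduction and Statement of Results}

This paper concerns the analytic singularities of solutions of
\begin{align}\label{P}
Pu=0,\qquad P=\sum_{|\alpha|\le m}c_\alpha(x;h)(hD_x)^\alpha,\qquad 0<h\le1,
\end{align}
where the $c_\alpha$ are polynomials in $h$ whose coefficients are complex-valued analytic functions on an open set $\Omega\subset\R^n$. We write the principal symbol as
\begin{align*}
p(x,\xi)=\sum c_\alpha(x;0)\xi^\alpha=a+ib,\qquad a,b\ \text{real}.
\end{align*}
After rescaling, this class includes all linear differential operators with analytic coefficients. It also includes the Schr\"odinger equations
\begin{align}\label{Sch}
\p_tu+q^w(x,D)u=0,
\end{align}
where $q$ is a complex quadratic form on $\R^{2n}$ and $q^w$ is its Weyl quantization.

When $\re q\ge0$, White \cite{W} proved that (\ref{Sch}) transports the global analytic singularities lying in the singular space $S$ of \cite{HP} and destroys all the others. Now $S$ is the set where $\re q$ and all iterated Poisson brackets of $\re q$ and $\im q$ vanish. The transport statement has a counterpart that requires no sign condition. By a theorem of Hanges and Sj\"ostrand \cite{HaS}, analytic singularities propagate along the flows of $H_a$ and $H_b$ inside the set where $a$, $b$ and all their brackets vanish. Our subject is the complementary question: can a solution be singular at a point where some bracket does \emph{not} vanish?

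We first fix the terminology. A family $u=(u_h)$ in $\mathcal D'(\Omega)$ is \emph{tempered} if for each $\chi\in C_0^\infty(\Omega)$ there is $N$ such that $\|\chi u_h\|_{H^{-N}}=O(e^{\epsilon/h})$ for every $\epsilon>0$. Let
\begin{align*}
\T_hv(x,\xi)=2^{-n/2}(\pi h)^{-3n/4}\int e^{i(x-y)\cdot\xi/h-(x-y)^2/2h}v(y)\,dy
\end{align*}
be the standard FBI transform. A point $\rho=(x_0,\xi_0)$ lies outside the \emph{microsupport} $\MS(u)$ if $\T_h(\chi u_h)=O(e^{-c/h})$ near $\rho$ for some $c>0$, where $\chi=1$ near $x_0$. We say that $P$ is \emph{analytic hypoelliptic at $\rho$} if, for all tempered $u$,
\begin{align*}
\rho\notin\MS(Pu)\ \Longrightarrow\ \rho\notin\MS(u).
\end{align*}

Let $\g=\bigoplus_{j\ge1}\g_j$ be the free real Lie algebra on two generators $A,B$, graded by length. Let $W\mapsto p_W$ be the homomorphism into the Poisson algebra with $p_A=a$ and $p_B=b$. The \emph{type} of $\rho$ is the least $k$ such that $p_W(\rho)\neq0$ for some $W\in\g_k$, and is infinite if there is no such $k$. At a point of finite type $k$, the brackets of length $k$ define a non-zero linear form
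\begin{align*}
\ell_\rho\in\g_k^*,\qquad \ell_\rho(W)=p_W(\rho).
\end{align*}

Points of type $1$ are elliptic. At a point of type $2$, $P$ is analytic hypoelliptic exactly when H\"ormander's bracket $\{a,b\}$ is positive \cite{SKK}. Tr\'epreau \cite{Tr1} proved hypoellipticity at points of type $3$, and at points of higher type subject to inequalities between the Egorov--H\"ormander numbers. Himonas \cite{Hi1,Hi2,Hi3} approached the problem by FBI methods, and treated odd type for semirigid operators and for a class of operators that are not semirigid. Hitrik and Zworski \cite{HZ} used the case of type $3$ to explain exponential decay in a model of twisted bilayer graphene. That model also has points of type $5$ to which Tr\'epreau's theorem does not apply, and Tao and Zworski handled them by a separate computation in the appendix of \cite{HZ}. To our knowledge, no general criterion has been available for any $k\ge4$.

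Our main result is a bracket condition for every $k$ and in every dimension.

\begin{theorem}\label{main}
For each $k\ge2$ there is a closed convex cone $\K_k\subset\g_k^*$ containing no line, equal to $\{0\}$ for odd $k$ and having non-empty interior for even $k$, such that the following holds for every operator (\ref{P}) and every point $\rho$ of type $k$.
\begin{enumerate}
\item[(a)] If $\ell_\rho\notin\K_k$, then $P$ is analytic hypoelliptic at $\rho$.
\item[(b)] If $\ell_\rho$ is in the interior of $\K_k$, then there is a tempered $u$ with $\MS(u)=\{\rho\}$ and $\MS(Pu)=\emptyset$.
\end{enumerate}
\end{theorem}

The cone is given in Definition \ref{cone} by a finite recursion involving only Lie brackets and the Hilbert transform. Its structure leads to the following statements.

\begin{theorem}\label{second}
Suppose that $p(\rho)=0$ and $dp(\rho)\ne0$.
\begin{enumerate}
\item[(a)] If $\rho$ has odd type, then $P$ is analytic hypoelliptic at $\rho$.
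\item[(b)] The type of $\rho$ is finite if and only if at least one of $P$ and $P^*$ is analytic hypoelliptic at $\rho$.
\item[(c)] Let $\rho$ have type $4$, and let $\mu_-\le\mu_+$ be the eigenvalues at $\rho$ of the symmetric matrix
\begin{align}\label{M}
\begin{pmatrix}H_a^2\{a,b\}&H_aH_b\{a,b\}\\ H_bH_a\{a,b\}&H_b^2\{a,b\}\end{pmatrix}.
\end{align}
Then $P$ is analytic hypoelliptic at $\rho$ if $\mu_-+(1+\sqrt2)^4\mu_+$ is positive, and is not if this number is negative.
\end{enumerate}
\end{theorem}

The same cone governs equations without a parameter. We write $\WF_A$ for the analytic wavefront set and $\WF^{1/2}$ for the global analytic, or $1/2$-Gelfand--Shilov, wavefront set \cite{Ho,W}. For $u\in\mathcal S'(\R^n)$, a non-zero point of $\R^{2n}$ lies outside $\WF^{1/2}(u)$ if $\T_1u(X)=O(e^{-c|X|^2})$ in a conic neighborhood of it.

\begin{theorem}\label{third}
Consider either of the following settings:
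\begin{enumerate}
\item[(i)] $P$ is an analytic differential operator with principal symbol $p$, acting on $\mathcal D'(\Omega)$, and $\WF=\WF_A$;
\item[(ii)] $P=p^w(x,D)$ for a homogeneous polynomial $p$ on $\R^{2n}$, acting on $\mathcal S'(\R^n)$, and $\WF=\WF^{1/2}$.
\end{enumerate}
Let $\rho$ have finite type $k\ge2$, with $\xi_0\ne0$ in case (i) and $\rho\ne0$ in case (ii). If $\ell_\rho\notin\K_k$, and in particular if $k$ is odd, then $\rho\notin\WF(Pu)$ implies $\rho\notin\WF(u)$. If $\ell_\rho$ is in the interior of $\K_k$, then there is $u\in L^2$ such that $\WF(Pu)=\emptyset$ and $\WF(u)$ is the ray through $\rho$.
\end{theorem}

Finally, we return to (\ref{Sch}). To $X\in\R^{2n}\setminus\{0\}$ we attach the type $k(X)$ and the form $\ell_X$ of the symbol $\tau-iq$ at a point over $X$ with $\tau=-\im q(X)$.

\begin{theorem}\label{fourth}
Let $q$ be any complex quadratic form on $\R^{2n}$, and let $u\in C(I;\mathcal S'(\R^n))$ solve (\ref{Sch}) on an open interval $I$. If $t\in I$ and $X\in\WF^{1/2}(u(t))$, then either $k(X)=\infty$, or $k(X)$ is even and $\ell_X\in\K_{k(X)}$. When $\re q\ge0$, all finite types are odd, and $k(X)=\infty$ exactly when $X\in S$.
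\end{theorem}

The regularization off $S$ in \cite{W} is therefore a consequence of parity alone.

\begin{remark}
Every non-zero $\ell\in\g_k^*$ occurs: take the left-invariant vector field $A+iB$ on the free nilpotent group of step $k$, at the covector $\ell$. Hence Theorem \ref{main} determines $\K_k$ uniquely. The theorem does not decide the case where $\ell_\rho$ lies on the boundary of $\K_k$. Propositions \ref{minor} and \ref{action} give a necessary and sufficient condition that covers this case too, but it involves the whole germ of $p$.
\end{remark}

\begin{remark}
For the Cauchy--Riemann vector field of an analytic hypersurface in $\C^2$, hypoellipticity means holomorphic extension to a prescribed side. In that case the finite type half of Theorem \ref{second}(b) corresponds to Tr\'epreau's extension theorem \cite{Tr2}. Parts (a) and (c) then correspond to the sector conditions of Baouendi--Treves \cite{BT} and Forn\ae ss--Rea \cite{FR}.
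\end{remark}

The proof starts from a known reduction. A suitable FBI transform, with weight $\Phi$, turns $P$ into $hD_{z_1}$. Hypoellipticity then follows if $\Phi$ cannot be touched from below by a plurisubharmonic function independent of $z_1$. This idea is attributed to Kashiwara; see \cite[Theorem 7.9]{Sj} and \cite{Tr1,HZ}. Using Poletsky's theorem, we show that such a function exists exactly when the \emph{action} $\int_\R\Phi(z(t))\,dt$ is non-negative on all small curves whose components $z_2,\dots,z_n$ extend holomorphically to the upper half-plane.

The main step is to compute this action. Once the antiholomorphic part $-s$ of $z_1$ is fixed, the action is strictly convex in the rest of the curve. We find an approximate minimizer by solving a factorization problem in the free nilpotent group, a problem that does not involve $P$. The minimum is then $\ell_\rho(V(s))$ up to higher order terms, where $V$ is a universal $\g_k$-valued form of degree $k$. The cone $\K_k$ is dual to the range of $V$. No coordinates adapted to the lower order brackets are needed, which is why no hypothesis on those brackets appears. The factorization is a form of Bishop's equation, and its use follows the method of attached discs of Boggess--Pitts \cite{BP} and Tumanov \cite{Tu}. The minimizers are analogous to Lempert's stationary discs.

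Section 2 recalls the FBI reduction. Section 3 relates hypoellipticity to the action, and Section 4 constructs the cone. Theorems \ref{main} and \ref{second} are proved in Section 5, and Theorems \ref{third} and \ref{fourth} in Section 6.

\bigskip
\noindent{\bf Notation}
\begin{itemize}
\item \emph{Brackets.} $H_f=\p_\xi f\cdot\p_x-\p_xf\cdot\p_\xi$ and $\{f,g\}=H_fg$, so that $[H_f,H_g]=H_{\{f,g\}}$. The same formulas are used for holomorphic functions of $(z,\zeta)$.
\item \emph{Coordinates.} $z=(z_1,z')\in\C\times\C^{n-1}$ and $e_1=(1,0,\dots,0)$.
\item \emph{Functions on the line.} $\A$ is the algebra $\bigcap_{2\le r<\infty}L^r(\R)$. The projections $\Pi_\pm$ onto positive and negative frequencies are bounded on $L^r$ for $1<r<\infty$, by the theorem of M. Riesz, and $\A_\pm=\Pi_\pm\A$. Elements of the subalgebra $\A_+$ are boundary values of Hardy class functions in the upper half-plane. A real element of $\A_+$ is zero. We use the same symbols for vector-valued functions.
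\item \emph{Nonlinear polynomials.} A polynomial is \emph{nonlinear} if it has no terms of degree $0$ or $1$. Since $\int fg\,dt=0$ for $f,g\in\A_+$,
\begin{align}\label{zero}
\int_\R F(f_1,\dots,f_m)\,dt=0\qquad\text{if $F$ is nonlinear and }f_1,\dots,f_m\in\A_+.
\end{align}
\end{itemize}

\section{Review of FBI Transforms and of the Normal Form}

The material of this section is standard. See \cite[Chapters 4, 6, 7, 9]{Sj} and \cite[Sections 2.5--2.9]{HS}, and \cite{HZ} for the semiclassical formulation.

An \emph{FBI phase at} $\rho=(x_0,\xi_0)$ is a holomorphic function $\varphi(z,y)$ near a point $(z_*,x_0)\in\C^{2n}$ at which
\begin{align*}
\p_y\varphi=-\xi_0,\qquad\im\p^2_{yy}\varphi>0,\qquad\det\p^2_{zy}\varphi\ne0.
\end{align*}
Given an elliptic classical analytic symbol $c$, and a cutoff $\chi$ with small support that equals $1$ near $x_0$, the associated FBI transform is
\begin{align*}
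Tu(z)=\int e^{i\varphi(z,y)/h}c(z,y;h)\chi(y)u_h(y)\,dy .
\end{align*}
Its weight $\Phi(z)=\sup_y(-\im\varphi(z,y))$, where $y$ is real and close to $x_0$, is analytic and strictly plurisubharmonic. The holomorphic canonical transformation $\kappa:(y,-\p_y\varphi)\mapsto(z,\p_z\varphi)$ maps the real points near $\rho$ onto
\begin{align*}
\Lambda_\Phi=\Big\{(z,\zeta):\zeta=\frac2i\p_z\Phi(z)\Big\}.
\end{align*}
We write $\kappa^\flat$ for the $z$-component of $\kappa$.

Let $H_\Phi$ be the space of families of holomorphic functions near $z_*$ that are $O(e^{(\Phi+\epsilon)/h})$ for every $\epsilon>0$. It contains $Tu$ for every tempered $u$. We write $f\equiv g$ if $f-g=O(e^{(\Phi-c)/h})$ for some $c>0$.

\begin{proposition}[Sj\"ostrand]\label{fbi}
\begin{enumerate}
\item[(i)] For any FBI transform $T$ at $\rho$ and any real $\rho'$ near $\rho$, we have $\rho'\notin\MS(u)$ if and only if $Tu\equiv0$ near $\kappa^\flat(\rho')$.
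\item[(ii)] For each $f\in H_\Phi$ there is a tempered $u$ with $Tu\equiv f$ near $z_*$.
\item[(iii)] If $p(\rho)=0$ and $dp(\rho)\ne0$, then $T$ can be chosen so that $p\circ\kappa^{-1}=\zeta_1$ and $TPu\equiv hD_{z_1}Tu$ near $z_*$ for all tempered $u$.
\end{enumerate}
\end{proposition}

Part (ii) holds for the standard transform by the Bergman reproducing formula. It follows in general because two FBI transforms at $\rho$ differ by an elliptic Fourier integral operator in the complex domain, which is invertible modulo $\equiv$. We also recall that $\MS(Pu)\subset\MS(u)$, and that $\MS(u)\cap\{\xi\ne0\}=\WF_A(u)$ if $u$ is independent of $h$.

At a point of finite type $k\ge2$ we automatically have $p=0$ and $dp\neq0$. In Sections 3 and 5 we fix $T$ as in (iii). Since $p(\rho)=0$, we have $\p_{z_1}\Phi(z_*)=0$. After translating $z$ and adding an affine function of $z'$ to $\varphi$, we may therefore assume
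\begin{align*}
z_*=0,\qquad\kappa(\rho)=0,\qquad\Phi(z)=O(|z|^2).
\end{align*}

\section{Plurisubharmonic Minorants and the Action of Curves}

In this section we reformulate analytic hypoellipticity as a variational problem.

\begin{definition}
Let $\phi$ be a continuous real function near $0\in\C^n$ with $\phi(0)=0$. A \emph{contact minorant} of $\phi$ is a plurisubharmonic function $\psi(z')$ such that $\psi(0)=0$ and $\psi(z')\le\phi(z_1,z')$ near $0$.
\end{definition}

\begin{proposition}\label{minor}
$P$ is analytic hypoelliptic at $\rho$ if and only if $\Phi$ has no contact minorant. If a smooth function $\phi\le\Phi$ with $\phi(0)=0$ has a contact minorant, then there is a tempered $u$ with $\rho\in\MS(u)\setminus\MS(Pu)$ and $\kappa^\flat(\MS(u))\subset\{\phi=\Phi\}$ near $0$.
\end{proposition}

\begin{proof}
Suppose that $\rho\in\MS(u)\setminus\MS(Pu)$. Then $hD_{z_1}Tu\equiv0$. Integrating in $z_1$ over a polydisc on which $|\Phi|$ is small enough gives $Tu\equiv f$, where $f_h(z')=Tu(0,z')$. As $\rho\in\MS(u)$, there are $h_j\to0$ and $z_j'\to0$ with $h_j\log|f_{h_j}(z'_j)|\to0$. Let $\psi$ be the upper semicontinuous regularization of $\limsup_jh_j\log|f_{h_j}|$. It is plurisubharmonic and $\psi\le\Phi$. Hartogs' lemma excludes $\psi(0)<0$, so $\psi$ is a contact minorant.

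Now let $\psi$ be a contact minorant of $\phi\le\Phi$. The Ohsawa--Takegoshi theorem \cite{OT}, applied to a point in a small ball, gives holomorphic functions $f_h(z')$ with
\begin{align*}
f_h(0)=1,\qquad\int|f_h|^2e^{-2\psi/h}\le Ce^{-2\psi(0)/h}=C,
\end{align*}
where $C$ depends only on the ball. Averaging over balls of radius $h$ gives $|f_h(z')|\le Ch^{1-n}e^{\phi(z)/h}$ near $0$. Choose $u$ with $Tu\equiv f$. Then $TPu\equiv0$, and Proposition \ref{fbi}(i) gives the stated properties. The choice $\phi=\Phi$ completes the proof of the first assertion.
\end{proof}

\begin{definition}
A curve $z:\R\to\C^n$ is \emph{admissible} if $z\in L^2\cap L^\infty$ and $z'\in\A_+$.
\end{definition}

\begin{proposition}\label{action}
Let $\phi$ be continuous near $0$ with $\phi(z)=O(|z|^2)$. Then $\phi$ has a contact minorant if and only if there is $\epsilon>0$ such that
\begin{align}\label{pos}
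\int_\R\phi(z(t))\,dt\ge0\qquad\text{for all admissible $z$ with }\|z\|_\infty<\epsilon .
\end{align}
\end{proposition}

\begin{proof}
Let $\psi$ be a contact minorant. Then $F(w)=C|w|^2-\psi(w)$ is non-negative and lower semicontinuous near $0\in\C^{n-1}$ for a suitable $C$. Let $z$ be a small admissible curve, and let $w$ be the holomorphic extension of $z'$. For $y>0$, the function $\psi(w(\cdot)-w(iy))$ is subharmonic and bounded above in the upper half-plane, and it vanishes at $iy$. The Poisson inequality, with $K_y(t)=y^2/(t^2+y^2)$, gives
\begin{align*}
\int K_y\,F(w(t)-w(iy))\,dt\le C\int K_y\,|w(t)-w(iy)|^2\,dt\le C\int|w(t)|^2\,dt .
\end{align*}
The last step holds because $w(iy)$ is the mean of $w$ with respect to $K_y\,dt$. As $y\to\infty$, we have $K_y\to1$ and $w(iy)\to0$. Fatou's lemma gives $\int F(w)\,dt\le C\int|w|^2\,dt$. Hence $\int\phi(z)\,dt\ge\int\psi(z')\,dt\ge0$.

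Conversely, assume (\ref{pos}). For a small $\delta<\epsilon/2$, put $m(z')=\min_{|z_1|\le\delta}\phi(z_1,z')$ on the ball $U=\{|z'|<\delta\}$. This function is continuous. By Poletsky's theorem \cite{Po},
\begin{align*}
\psi(z')=\inf_f\frac1{2\pi}\int_0^{2\pi}m(f(e^{i\vartheta}))\,d\vartheta
\end{align*}
is plurisubharmonic, where $f$ runs over the holomorphic maps from a neighborhood of the closed unit disc to $U$ with $f(0)=z'$. Clearly $\psi\le m\le\phi$, so it remains to exclude $\psi(0)<0$.

Suppose that some $f$ with $f(0)=0$ has mean $-c<0$. Let $G$ be the outer function in the upper half-plane with $|G|=1$ on $[-R,R]$ and $|G(t)|=(1+|t|-R)^{-1}$ elsewhere on $\R$. For $\lambda>0$ put
\begin{align*}
z'(t)=f(e^{i\lambda t}G(t)).
\end{align*}
On $[-R,R]$ choose $z_1(t)$ measurably so that $|z_1|\le\delta$ and $\phi(z)=m(z')$, and put $z_1=0$ elsewhere. Since $|z'|\le\delta|G|$ by the Schwarz lemma, $z$ is admissible, and $\|z\|_\infty<\epsilon$.

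The integral of $\phi(z)$ over $|t|>R$ is bounded independently of $R$ and $\lambda$. The integral over $[-R,R]$ tends to $-2Rc$ as $\lambda\to\infty$. To see this, approximate $m\circ f$ on the circle by trigonometric polynomials and use the Riemann--Lebesgue lemma. Taking first $R$ and then $\lambda$ large contradicts (\ref{pos}).
\end{proof}

\section{Factorization in the Free Nilpotent Group and the Cone $\K_k$}

This section does not involve $P$. Fix $k\ge2$, and identify $\n=\g/\bigoplus_{j>k}\g_j$ with $\g_1\oplus\dots\oplus\g_k$. For $W$ in the complexification $\n_\C$, let $W_j$ be its component in the $j$th layer. Conjugation, $\re$ and $\im$ refer to the real form $\n$. We write $W*W'=\log(e^We^{W'})$ for the Campbell--Hausdorff product, and put
\begin{align*}
L=A+iB.
\end{align*}
The coordinates of $W_j$ are given weight $j$, and the scalar variable $s$ weight $1$.

\begin{lemma}\label{fact}
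For each $s\in\A_-$ there is a unique real curve $Y=Y_1+\dots+Y_{k-1}\in\A$ such that
\begin{align}\label{Z}
Z(t)=Y(t)*(s(t)L)
\end{align}
satisfies $Z_1,\dots,Z_{k-1}\in\A_+$. The function $N=|s|+\sum_j|Y_j|^{1/j}$ obeys
\begin{align}\label{N}
\|N\|_r\le C_r\|s\|_r,\qquad k\le r<\infty .
\end{align}
Moreover, $s\mapsto Z_k$ is the restriction to the diagonal of an $\R$-multilinear map that is bounded from $(L^k)^k$ to $L^1$.
\end{lemma}

\begin{proof}
We have $Z_j=Y_j+R_j$, where $R_1=sL$ and $R_j$ is a polynomial in $s,Y_1,\dots,Y_{j-1}$, homogeneous of weight $j$. For real $Y_j$, the condition $Z_j\in\A_+$ is equivalent to
\begin{align}\label{rec}
Y_j=-2\re\Pi_-R_j .
\end{align}
This determines $Y$. By induction, H\"older's inequality and the theorem of M. Riesz, $Y_j$ comes from an $\R$-multilinear map that is bounded from $(L^r)^j$ to $L^{r/j}$ whenever $j<r<\infty$. Since $j<k$ and $Z_k=R_k$, both remaining claims follow.
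\end{proof}

\begin{definition}\label{cone}
With $Z$ as in (\ref{Z}), put
\begin{align*}
V(s)=\int_\R\im Z_k(t)\,dt\in\g_k,\qquad
\K_k=\{\ell\in\g_k^*:\ \ell(V(s))\ge0\ \text{for all }s\in\A_-\}.
\end{align*}
\end{definition}

Evidently $\K_k$ is a closed convex cone. By Lemma \ref{fact}, $V$ is continuous for the $L^k$ norm, and
\begin{align}\label{hom}
|V(s)|\le C\|s\|_k^k,\qquad V(\lambda s)=\lambda^kV(s),\quad\lambda\in\R .
\end{align}
For $k=2$ we find $Z_2=-i|s|^2[A,B]$. Thus $\K_2=\{\ell:\ell([A,B])\le0\}$, in agreement with the classical criterion.

We call an element of $\A$ \emph{band-limited} if its Fourier transform has compact support. Such functions are bounded and continuous, and those in $\A_-$ are dense in $\A_-$ for the $L^k$ norm. By (\ref{rec}), $Y$ is band-limited whenever $s$ is.

The next proposition is the analogue, for our factorization, of Tumanov's theorem \cite{Tu} that discs attached to a minimal manifold fill a wedge. Here it has a short direct proof.

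\begin{proposition}\label{span}
The vectors $V(s)$, $s\in\A_-$, span $\g_k$.
\end{proposition}

\begin{proof}
Let $\ell\in\g_k^*$ annihilate every $V(s)$. Extend it complex linearly to $\n_\C$, by zero on the lower layers. Put $g=g_s=e^Y$ and $g_+=e^Z=ge^{sL}$. For $\sigma\in\A_-$, let a dot denote the derivative along $s+\epsilon\sigma$ at $\epsilon=0$. The curve $\eta=g^{-1}\dot g$ is real, and
\begin{align}\label{var}
\Ad_g(\eta+\sigma L)=\dot g_+g_+^{-1}=\dot Z+\tfrac12[Z,\dot Z]+\cdots.
\end{align}
The layers $j<k$ of the right side belong to $\A_+$. Its top layer is $\dot Z_k$ plus a nonlinear polynomial in elements of $\A_+$. We apply $\ell$, integrate, take imaginary parts and use (\ref{zero}). This gives
\begin{align*}
0=\ell(\dot V)=\im\int\sigma\,Q(g)\,dt,\qquad\text{where }Q(g)=\ell(\Ad_gL).
\end{align*}
Now $Q(g)=Q(g_+)$ is a polynomial in $Z_1,\dots,Z_{k-1}$ without constant term, so it lies in $\A_+$. The choice $\sigma=i\overline{Q(g)}$ shows that $Q(g_s)=0$ for every $s$.

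Let $\mathcal I$ be the space of polynomials on the real group $\exp\n$ that are independent of the top layer and vanish at $g_s(0)$ for every band-limited $s\in\A_-$. We have shown that $Q\in\mathcal I$. We claim that $\mathcal I$ is stable under the left-invariant vector fields in $\g_1$.

Fix a band-limited $s$. Take $\sigma=e^{-i\lambda t}\sigma_0$, where $\sigma_0$ is band-limited and $\lambda$ is large, and put $\eta'=-\sigma L-\bar\sigma\bar L$. For large $\lambda$ we have $\sigma\in\A_-$ and
\begin{align*}
\Ad_g(\eta'+\sigma L)=-\bar\sigma\Ad_g\bar L\in\A_+ .
\end{align*}
Comparing with (\ref{var}), we see that the layers $j<k$ of the real curve $\Ad_g(\eta-\eta')$ lie in $\A_+$, and hence vanish. So $\eta=\eta'$ modulo $\g_k$. For $F\in\mathcal I$, differentiating $F(g_{s+\epsilon\sigma}(0))=0$ now gives $(\eta'(0)F)(g_s(0))=0$. Since $\sigma_0(0)$ is arbitrary, $\eta'(0)$ is an arbitrary element of $\g_1$. This proves the claim.

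Taking $s=0$ shows that all elements of $\mathcal I$ vanish at the identity. Applying this to $W^1\cdots W^{k-1}Q$, with $W^i\in\g_1$, gives $\ell(\ad W^1\cdots\ad W^{k-1}L)=0$. The real and imaginary parts of these brackets span $\g_k$, so $\ell=0$.
\end{proof}

For a special family of forms $\ell$, we can evaluate $\ell(V(s))$ in closed form. Let $\phi$ be a real homogeneous polynomial of degree $k$ on $\R^2_{x,y}=\C$, and define a representation of $\g$ by
\begin{align*}
\pi(A)=\p_x+i\p_y\phi,\qquad\pi(B)=\p_y-i\p_x\phi .
\end{align*}
Then $\pi([A,B])=-i\Delta\phi$. For $j\ge2$, the elements of $\g_j$ act as multiplication by purely imaginary homogeneous polynomials of degree $k-j$. So $\pi$ descends to $\n$, and $\pi=i\ell_\phi$ on $\g_k$ for some $\ell_\phi\in\g_k^*$.

\begin{lemma}\label{model}
We have $\ell_\phi(V(s))=\int_\R\phi(-2\overline{s(t)})\,dt$.
\end{lemma}

\begin{proof}
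For $W\in\n_\C$, write $\pi(W)=v\cdot\nabla+c_W$, where $v\in\C^2$ consists of the coordinates of $W_1$ and $c_W$ is a polynomial. The representation integrates on entire functions on $\C^2$, and $(e^{\pi(W)}e^{-\phi})(0)=e^{\Theta(W)}$ with
\begin{align*}
\Theta(W)=\int_0^1c_W(\tau v)\,d\tau-\phi(v).
\end{align*}
This equals $i\ell_\phi(W_k)$ plus a nonlinear polynomial in $W_1,\dots,W_{k-1}$. Since $\pi(L)e^{-\phi}=0$, we have $\Theta(Z)=\Theta(Y)$. As $Y$ is real and $Y_1=-2\re(sL)$, we have $\re\Theta(Y)=-\phi(-2\bar s)$. On the other hand, (\ref{zero}) gives $\int\re\Theta(Z)\,dt=-\ell_\phi(V(s))$.
\end{proof}

Let $\iota$ be the automorphism of $\g$ with $\iota A=A$ and $\iota B=-B$.

\begin{corollary}\label{struct}
\begin{enumerate}
\item[(i)] $\K_k\cap(-\K_k)=\{0\}$, and $\K_k=\{0\}$ for odd $k$.
\item[(ii)] For even $k$ the interior of $\K_k$ is non-empty. For each $\ell$ in it there is $c>0$ with $\ell(V(s))\ge c\|s\|_k^k$ for all $s\in\A_-$.
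\item[(iii)] $\ell\circ\iota\in\K_k$ if and only if $-\ell\in\K_k$.
\end{enumerate}
\end{corollary}

\begin{proof}
Part (i) follows from Proposition \ref{span} and (\ref{hom}).

For even $k$, Lemma \ref{model} with $\phi(w)=|w/2|^k$ gives a form $\ell_0$ with $\ell_0(V(s))=\|s\|_k^k$. It is an interior point by (\ref{hom}). If $\ell$ is any interior point, then $\ell-c\ell_0\in\K_k$ for some $c>0$. This proves (ii).

The antilinear automorphism $W\mapsto\iota\overline W$ fixes $L$, and the operation $\tilde f(t)=\overline{f(-t)}$ preserves $\A_\pm$. Applying the automorphism to (\ref{Z}) at time $-t$ gives $V(\tilde s)=-\iota V(s)$, and (iii) follows.
\end{proof}

\section{Expansion of the Action and the Proofs of Theorems \ref{main} and \ref{second}}

Let $\rho$ have finite type $k\ge2$. We now transplant the curves of Section 4 to $\Lambda_\Phi$. For real $Y=Y_1+\dots+Y_{k-1}$, write $|Y|_w=\sum|Y_j|^{1/j}$.

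\begin{lemma}\label{expand}
There are polynomials $\gamma(Y)$ and $\beta(Y)$ of weight at most $k-1$ with values in $\C^n$, and a real polynomial $E(Y)$ of weight at most $k$, all vanishing at $0$, such that for small $Y$
\begin{align}\label{taylor}
\Phi(\gamma(Y))=E(Y)+O(|Y|_w^{k+1}),\qquad\frac2i\p_z\Phi(\gamma(Y))=\beta(Y)+O(|Y|_w^k).
\end{align}
If $Y$ is the curve associated with any $s\in\A_-$, then
\begin{align}\label{disc}
\gamma(Y)+se_1\in\A_+,\qquad\beta(Y)\in\A_+,\qquad\int_\R E(Y)\,dt=\ell_\rho(V(s)).
\end{align}
\end{lemma}

\begin{proof}
Using $\kappa$, we regard $p_W$, for $W\in\g\otimes\C$, as a holomorphic function of $(z,\zeta)$ near $0$. Then $p_L=\zeta_1$. We add a variable $\theta\in\C$ and use the prequantum lift of Kostant and Souriau,
\begin{align*}
\widehat W=H_{p_W}+(p_W-\zeta\cdot\p_\zeta p_W)\,\p_\theta .
\end{align*}
The map $W\mapsto\widehat W$ is a Lie algebra homomorphism, and $\widehat L=\p_{z_1}$.

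For small $W$ in the first $k$ layers, let $(z(W),\zeta(W),\theta(W))$ be the image of the origin under the time one flow of $\widehat W$. If $W$ is real, then the flow of $H_{p_W}$ preserves $\Lambda_\Phi$, on which $p_W$ is real and $d\Phi=-\im(\zeta\cdot dz)$. Along this flow, the derivative of $\im\theta-\Phi(z)$ is $\im p_W=0$. Therefore
\begin{align}\label{real}
\zeta(Y)=\frac2i\p_z\Phi(z(Y)),\qquad\im\theta(Y)=\Phi(z(Y))\qquad\text{for real }Y.
\end{align}
Let $\gamma$ and $\beta$ consist of the terms of weight at most $k-1$ in the Taylor series of $z(\cdot)$ and $\zeta(\cdot)$. Let $\Theta$ consist of the terms of weight at most $k$ in that of $\theta(\cdot)$, and put $E=\im\Theta$. Since $z(Y)-\gamma(Y)=O(|Y|_w^k)$ and $d\Phi(0)=0$, (\ref{real}) implies (\ref{taylor}).

For a holomorphic function $F$, the Taylor series of $F(z(W),\zeta(W),\theta(W))$ is $(e^{\widehat W}F)(0)$. Put $Z=Y*(sL)$. By the Campbell--Hausdorff formula, $e^{\widehat Z}=e^{\widehat Y}e^{s\p_{z_1}}$ up to terms of weight greater than $k$ in $(s,Y)$. Each $Z_j$ is homogeneous of weight $j$, so we obtain the exact polynomial identities
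\begin{align*}
\gamma(Y)+se_1=\gamma(Z),\qquad\beta(Y)=\beta(Z),\qquad\Theta(Y)=\Theta(Z).
\end{align*}
The first two right sides are polynomials in $Z_1,\dots,Z_{k-1}$ without constant term. This gives the first two claims in (\ref{disc}). The linear part of $\Theta(Z)$ is $\sum_jp_{Z_j}(\rho)=\ell_\rho(Z_k)$, because $\rho$ has type $k$. The remainder is a nonlinear polynomial in $Z_1,\dots,Z_{k-1}$, so (\ref{zero}) gives the third claim.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
The properties of $\K_k$ were established in Corollary \ref{struct}.

(a) If $\ell_\rho\notin\K_k$, there is a band-limited $s\in\A_-$ with $\ell_\rho(V(s))<0$. The corresponding function $N$ is bounded and lies in $L^{k+1}$. Let $Y^\epsilon=\sum\epsilon^jY_j$ be the curve associated with $\epsilon s$. By Lemma \ref{expand}, $\gamma(Y^\epsilon)$ is admissible, its supremum norm is $O(\epsilon)$, and
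\begin{align*}
\int\Phi(\gamma(Y^\epsilon))\,dt=\epsilon^k\ell_\rho(V(s))+O(\epsilon^{k+1})<0
\end{align*}
for small $\epsilon>0$. Propositions \ref{action} and \ref{minor} show that $P$ is analytic hypoelliptic at $\rho$.

(b) Here $k$ is even. We shall verify (\ref{pos}) for
\begin{align*}
\phi(z)=\Phi(z)-|z|^{k+2}.
\end{align*}
The projections $\Pi_\pm$ are unbounded on $L^\infty$, so our comparison curves need not stay near $0$. We therefore begin by extending $\phi$. Let $\Phi_2$ be the quadratic part of $\Phi$, let $\chi\in C_0^\infty(\C^n)$ equal $1$ near $0$, and put
\begin{align*}
\tilde\phi=\Phi_2+\chi(z/\delta)(\phi-\Phi_2).
\end{align*}
The Hessian of $\tilde\phi-\Phi_2$ is $O(\delta)$ on all of $\C^n$. For $v\in\A_+$, the pluriharmonic part of $\Phi_2(v)$ integrates to zero by (\ref{zero}), and the remaining part is the positive definite Levi form. Fix $\delta$ small. Taylor's formula then gives $c_0>0$ such that
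\begin{align}\label{convex}
\int\tilde\phi(w+v)\,dt\ge\int\tilde\phi(w)\,dt+2\re\int\p_z\tilde\phi(w)\cdot v\,dt+c_0\|v\|_2^2,\qquad w\in\A,\ v\in\A_+.
\end{align}
Furthermore, for all real $Y$,
\begin{align}\label{global}
|\tilde\phi(\gamma(Y))-E(Y)|\le C\big(|Y|_w^{k+1}+|Y|_w^{2k}\big),\qquad
\Big|\frac2i\p_z\tilde\phi(\gamma(Y))-\beta(Y)\Big|\le C|Y|_w^k .
\end{align}
For small $Y$ this follows from (\ref{taylor}). For the other $Y$ it follows from $\tilde\phi=O(|z|^2)$, $\p_z\tilde\phi=O(|z|)$ and the bounds on the weights of $\gamma$, $\beta$ and $E$.

Let $z$ be admissible with $\|z\|_\infty<\epsilon$, where $\epsilon\le1$ is so small that $\phi(z)=\tilde\phi(z)$. Put $s=-\Pi_-z_1$, and let $Y$ and $N$ be as in Lemma \ref{fact}. By (\ref{disc}), $v=z-\gamma(Y)$ lies in $\A_+$ and $\int\beta(Y)\cdot v\,dt=0$. From (\ref{convex}) with $w=\gamma(Y)$, (\ref{global}) and (\ref{disc}), we get
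\begin{align*}
\int\phi(z)\,dt\ge\ell_\rho(V(s))-C\int(N^{k+1}+N^{2k})\,dt-C\|N^k\|_2\|v\|_2+c_0\|v\|_2^2 .
\end{align*}
We complete the square in $\|v\|_2$ and apply (\ref{N}) and Corollary \ref{struct}(ii). The result is
\begin{align}\label{lower}
\int\phi(z)\,dt\ge c\|s\|_k^k-C\big(\|s\|_{k+1}^{k+1}+\|s\|_{2k}^{2k}\big).
\end{align}

It remains to exploit the smallness of $z$. Let $s^\#$ be the sharp maximal function of $s$. Since $\Pi_-$ maps $L^\infty$ to BMO, we have $s^\#\le C\epsilon$. By the Fefferman--Stein theorem \cite{FS}, $\|s^\#\|_r$ and $\|s\|_r$ are comparable for $s\in L^r$ and $1<r<\infty$. Hence, for $r>k$,
\begin{align*}
\|s\|_r^r\le C\|s^\#\|_r^r\le C\epsilon^{r-k}\|s^\#\|_k^k\le C\epsilon^{r-k}\|s\|_k^k .
\end{align*}
The right side of (\ref{lower}) is thus at least $(c-C\epsilon)\|s\|_k^k$, with constants independent of $z$. This proves (\ref{pos}) for small $\epsilon$.

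By Propositions \ref{action} and \ref{minor}, there is a tempered $u^0$ such that $\rho\notin\MS(Pu^0)$ and $\MS(u^0)\cap K=\{\rho\}$ for a small closed ball $K$ centered at $\rho$. Take $\chi\in C_0^\infty(\Omega)$ equal to $1$ near the projection of $K$, and put
\begin{align}\label{packet}
u_h=\T_h^*\big(1_K\T_h(\chi u^0_h)\big).
\end{align}
Recall that $\T_h^*\T_h=I$, and that the kernel of $\T_h\T_h^*$ has modulus $(2\pi h)^{-n}e^{-|X-X'|^2/4h}$. It follows that $\rho\notin\MS(u-u^0)$. It also follows that for each neighborhood $U$ of $\rho$ there are $C,c>0$ with
\begin{align}\label{tail}
|\T_hu_h(X)|\le Ce^{-c(1+|X|^2)/h},\qquad X\in\R^{2n}\setminus U .
\end{align}
Thus $\MS(u)=\{\rho\}$ and $\MS(Pu)=\emptyset$.
\end{proof}

For Theorem \ref{second}(b) we also need singular solutions at points of infinite type. The construction is the familiar one of a positive phase along a leaf, as in \cite{BTZ}.

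\begin{proposition}\label{inf}
If $\rho$ has infinite type and $dp(\rho)\ne0$, then $P$ is not analytic hypoelliptic at $\rho$.
\end{proposition}

\begin{proof}
By Nagano's theorem, there is an analytic submanifold $\Gamma\subset\Lambda_\Phi$ through $0$ whose tangent spaces are spanned by the fields $H_{p_W}$, $W\in\g$. Every $p_W|_\Gamma$ vanishes to infinite order at $0$, and hence identically. So $\Gamma$ is isotropic. Its complexification $\Gamma_\C$ is isotropic, lies in $\{\zeta_1=0\}$, and is tangent to $H_p=\p_{z_1}$.

In the coordinate $z$, the symplectic form of $\Lambda_\Phi$ is a K\"ahler form. The projection $\Gamma^\flat\subset\C^n$ of $\Gamma$ is therefore totally real. Consequently $\Gamma_\C$ is locally a graph $\zeta=(0,\zeta'(z'))$ over a complex submanifold $\C\times M'$ in which $\Gamma^\flat$ is maximally totally real. The form $\zeta'\cdot dz'$ is closed on $M'$, so there is a holomorphic function $f(z')$ with $f(0)=0$ and $\p_{z'}f=\zeta'$ at all points of $M'$. Then $F=\Phi+\im f$ and $dF$ vanish on $\Gamma^\flat$.

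Choose holomorphic coordinates $(\omega,w)$ with $w=w(z')$ and $\Gamma^\flat=\{\im\omega=0,\ w=0\}$. The quadratic part of $F$ depends only on $(\im\omega,w)$. It is strictly plurisubharmonic, hence positive definite in $\im\omega$. Completing the square writes it as
\begin{align*}
F_1(\im(\omega+Jw))+F_2(w),
\end{align*}
with $F_1$ positive definite and $J$ complex linear. Restricting to $\omega=-Jw$ shows that $F_2$ is strictly plurisubharmonic. Let $F_3$ be its pluriharmonic part. Then $F-F_3(w)$ vanishes to second order on $\Gamma^\flat$ and has positive definite transversal Hessian, so it is non-negative near $0$. Thus $F_3(w)-\im f$ is a contact minorant of $\Phi$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{second}]
Part (a) holds because $\ell_\rho\ne0$ and $\K_k=\{0\}$.

(b) The operator $P^*$ has principal symbol $\bar p$, so $\rho$ has the same type for $P^*$ as for $P$. If the type is infinite, Proposition \ref{inf} applies to both operators. If it is finite, the form attached to $P^*$ is $\ell_\rho\circ\iota$. By Corollary \ref{struct}(i) and (iii), the forms $\ell_\rho$ and $\ell_\rho\circ\iota$ cannot both lie in $\K_4$, $\K_6$, or any other $\K_k$.

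(c) A form on $\g_4$ is determined by its matrix (\ref{M}), and the matrix of $\ell_\phi$ is the Hessian of $-\Delta\phi$. Let $(x_-,x_+)$ be positively oriented orthonormal coordinates on $\R^2$ in which (\ref{M}) is $\mathrm{diag}(\mu_-,\mu_+)$. Then $\ell_\rho=\ell_\phi$ for $\phi=-(\mu_-x_-^4+\mu_+x_+^4)/24$.

The curve $-2\bar s$ is an arbitrary element of $\A_+$. Its coordinates are therefore $(f,\mathcal Hf)$, where $f\in\A$ is an arbitrary real function and $\mathcal H$ is the Hilbert transform. By Lemma \ref{model},
\begin{align*}
24\,\ell_\rho(V(s))=-\mu_-\|f\|_4^4-\mu_+\|\mathcal Hf\|_4^4 .
\end{align*}
The norm of $\mathcal H$ on real $L^4(\R)$ is $\cot(\pi/8)=1+\sqrt2$, by results of Gohberg--Krupnik and Pichorides \cite{Pi}. Hence $\K_4=\{\mu_-+(1+\sqrt2)^4\mu_+\le0\}$, and Theorem \ref{main} gives (c).
\end{proof}

\section{Classical and Global Singularities and the Proofs of Theorems \ref{third} and \ref{fourth}}

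Let $R_hu(x)=h^{-n/4}u(x/\sqrt h)$. Then $\T_hR_hu(X)=h^{-n/2}\T_1u(X/\sqrt h)$, so that
\begin{align}\label{scale}
\WF^{1/2}(u)=\MS(R_hu)\setminus\{0\},\qquad u\in\mathcal S'(\R^n).
\end{align}

\begin{proof}[Proof of Theorem \ref{third}]
Let $m$ be the degree of $p$. Put $P_h=h^mP$ in case (i), and $P_h=h^{m/2}R_hPR_h^{-1}=p^w(x,hD)$ in case (ii). These operators have the form (\ref{P}) and principal symbol $p$. The regularity statement follows from Theorem \ref{main}(a), applied to $u$ in case (i) and to $R_hu$ in case (ii).

Now let $\ell_\rho$ be an interior point, and let $u_h$ be the family (\ref{packet}) for $P_h$. As $\MS(u)\ne\emptyset$, there is a sequence $h_j\to0$, as sparse as we please, with $h_j\log\|u_{h_j}\|_{L^2}\to0$. Put $v_j=u_{h_j}/\|u_{h_j}\|_{L^2}$. This normalization preserves exponential smallness, and in particular (\ref{tail}).

In case (ii), put $u=\sum j^{-2}R_{h_j}^{-1}v_j\in L^2$. By (\ref{packet}), $P_{h_j}v_j$ also satisfies (\ref{tail}), and it does so for all $X$ because $\MS(P_hu_h)=\emptyset$. Rescaling gives
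\begin{align*}
|\T_1PR_{h_j}^{-1}v_j(X)|\le Ce^{-c/h_j-c|X|^2},\qquad X\in\R^{2n}.
\end{align*}
The same bound holds for $\T_1R_{h_j}^{-1}v_j$ outside $h_j^{-1/2}U$. Hence $\WF^{1/2}(Pu)=\emptyset$ and $\WF^{1/2}(u)\subset\R_+\rho$. For small $U$ the sets $h_j^{-1/2}U$ are disjoint, and for large $j$ the $L^2$ norm of $\T_1u$ on the $j$th set is at least $j^{-2}/2$. So $\WF^{1/2}(u)\ne\emptyset$.

In case (i), put $u=\sum j^{-2}v_j$. Formula (\ref{packet}) writes $v_j$ as a superposition of Gaussians centered in $K$, with coefficients that are exponentially small away from $\rho$. We read off three facts:
\begin{itemize}
\item $v_j$ is entire, and $|v_j(x)|\le C_\epsilon e^{(\epsilon+C|\im x|)/h_j}$ for $|\im x|\le1$;
\item $v_j$ is exponentially small in a complex neighborhood of each real $x\ne x_0$, and in $H^1$ outside each real neighborhood of $x_0$;
\item $|\hat v_j(\xi)|\le Ce^{-c/h_j-c|\xi|}$ when $h_j\xi$ lies outside a given neighborhood of $\xi_0$.
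\end{itemize}
The last two show that $\WF_A(u)\subset\{x_0\}\times\R_+\xi_0$. They also show that $u\notin H^1(\R^n)$, although $u$ is in $H^1$ outside each neighborhood of $x_0$. So $\WF_A(u)$ is the whole ray.

It remains to prove that $Pu$ is analytic at $x_0$. Let $h=h_j$ and $w=P_hv_j$, and let $\chi=1$ near $x_0$. For $x$ near $x_0$, Fourier inversion gives
\begin{align*}
w(x)=c_nh^{-n/4}\int\T_h(\chi w)(x,\xi)\,d\xi .
\end{align*}
The integrand is exponentially small for bounded $\xi$, because $\MS(P_hu_h)=\emptyset$. For large $\xi$, we deform the contour to $y-i\delta\chi_1(y)\xi/|\xi|$, where $0\le\chi_1\le1$ equals $1$ near $x_0$ and is supported where $\chi=1$. The first fact above then gives a bound $O(e^{-c/h})$, uniformly in $\xi$. Integration by parts gives a second bound $O(e^{\epsilon/h}(1+|\xi|)^{-2n-2})$. Taking the geometric mean of the two bounds, we find that $w=O(e^{-c/h})$ in a real neighborhood of $x_0$. By the two-constants theorem this persists in a complex neighborhood, where $\sum j^{-2}Pv_j$ therefore converges uniformly.
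\end{proof}

\begin{proof}[Proof of Theorem \ref{fourth}]
We may take $t=0$. The family $U_h(t,y)=(R_hu(t))(y)$ is tempered and satisfies
\begin{align*}
(hD_t-iq^w(y,hD_y))U_h=0 .
\end{align*}
For small $t$, the transposed equation has Gaussian solutions $c(t)e^{i\varphi_t(z,y)/h}$, analytic in $t$, with $c(0)=1$. Here $\varphi_t$ is the quadratic form determined by the Riccati equation
\begin{align*}
i\p_t\varphi_t=q(y,-\p_y\varphi_t),\qquad\varphi_0(z,y)=\tfrac i2(z-y)^2 .
\end{align*}
Consequently,
\begin{align}\label{cons}
f_h(z)=\int c(t)e^{i\varphi_t(z,y)/h}U_h(t,y)\,dy
\end{align}
does not depend on $t$. Let $\Phi_t$ be the weight of $\varphi_t$. Write $X=(x_0,\xi_0)$ and $z_X=x_0-i\xi_0$. By (\ref{scale}), we have $X\notin\WF^{1/2}(u(0))$ provided that
\begin{align}\label{goal}
f_h(z)=O(e^{(\Phi_0(z_X)-c)/h})\qquad\text{near }z_X .
\end{align}

If $k(X)=1$, then $\p_t\Phi_t(z_X)|_{t=0}=\re q(X)\ne0$. So $\Phi_t(z_X)<\Phi_0(z_X)$ for some small $t$, and (\ref{cons}) gives (\ref{goal}).

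Suppose next that $2\le k(X)<\infty$ and $\ell_X\notin\K_{k(X)}$. By Theorem \ref{main}, the point $\rho=(0,x_0;-\im q(X),\xi_0)$ lies outside $\MS(U)$. For large $M$,
\begin{align*}
\varphi(z_0,z;t,y)=\tfrac{iM}2(z_0-t)^2+\varphi_t(z,y)
\end{align*}
is an FBI phase at $\rho$, with $z_*=(0,z_X)$. Indeed, $-\p_t\varphi=iq(X)=-\im q(X)$ at the base point, the imaginary part of the Hessian in $(t,y)$ is positive for large $M$, and the mixed Hessian is block triangular and invertible.

We use the amplitude $c(t)$ and a cutoff $\chi_1(t)\chi_2(y)$. If $\chi_1$ has small enough support, removing $\chi_2$ causes an exponentially small error. By (\ref{cons}),
\begin{align*}
TU(0,z)\equiv f_h(z)\int\chi_1(t)e^{-Mt^2/2h}\,dt .
\end{align*}
The integral is comparable to $h^{1/2}$, and the weight of $\varphi$ at $z_*$ is $\Phi_0(z_X)$. Proposition \ref{fbi}(i) now gives (\ref{goal}). This proves the first assertion.

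Finally, let $\re q\ge0$. The singular space $S$ consists of the points whose $H_{\im q}$-orbit stays in $\{\re q=0\}$. It therefore contains all points of infinite type. Conversely, the quadratic forms whose differential vanishes on $S$ form a Lie algebra that contains $\re q$ and is stable under $H_{\im q}$. So every point of $S$ has infinite type.

At a point $\rho$ of finite type $k\ge2$, we have for real $Y$
\begin{align*}
b(\exp(H_{p_Y})\rho)=\ell_\rho\big((e^{\ad Y}B)_k\big)+O(|Y|_w^k).
\end{align*}
The leading term is homogeneous of weight $k-1$. It is not identically zero, since the brackets $\ad W^1\cdots\ad W^{k-1}B$ with $W^i\in\g_1$ span $\g_k$. Replacing $Y_j$ by $(-1)^jY_j$ multiplies it by $(-1)^{k-1}$. As $b=-\re q$ does not change sign, $k$ must be odd.
\end{proof}

\end{document}
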